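\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{theo}[intro]{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\ricci}{Ricci}
\DeclareMathOperator{\ricm}{Ric_-}
\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\capa}{cap}
\def\R{\mathbb R}\def\bS{\mathbb S}\def\cC{\mathcal C}
\def\dv{\,\mathrm{dv}}\def\ka{\mathrm{k}}\def\II{\mathrm{II}}
\def\la{\langle}\def\ra{\rangle}\def\eps{\varepsilon}

\begin{document}
\title[Sharp volume growth estimates]{Sharp volume growth estimates under a gauge or a spectral condition on the Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete $n$-manifold has at most Euclidean volume growth as soon as $\Delta-\frac{n-2}{n-1}\ricm$ is gaugeable. No Sobolev inequality is needed and the constant $\frac{n-2}{n-1}$ is optimal. For $n\ge4$ we also find the optimal dependence on the gauge. We then ask whether, in presence of a Euclidean Sobolev inequality, the non negativity of $\Delta-\lambda\ricm$ is enough. In dimension $3$ it is, exactly when $\lambda>\frac12$. In dimension $n\ge 4$ it is not, however large $\lambda$ is.
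\end{abstract}
\maketitle

\section{Introduction}

Which spectral conditions on the curvature force geodesic balls to grow at most like Euclidean ones? For surfaces, the answer is due to P.~Castillon \cite{Cast}: if $\Delta+\lambda K_g$ is non negative for some $\lambda>\frac14$, then balls of radius $R$ have area at most $c(\lambda)R^2$.

In this paper $(M^n,g)$ is a connected complete Riemannian manifold, $n\ge3$, and $\Delta=-\dive\nabla$. We write $\ricm$ for the smallest non negative function such that $\ricci\ge-\ricm g$, and $\omega_n$ for the volume of the Euclidean unit ball. The operator $L_\lambda=\Delta-\lambda\ricm$ is \emph{non negative} if
$$\forall\psi\in\cC_0^\infty(M)\colon\quad\lambda\int_M\ricm\psi^2\dv_g\le\int_M|d\psi|^2\dv_g .$$
It is \emph{gaugeable with constant $\gamma$}, which is a stronger property, if there is a function $h$ with $L_\lambda h=0$ and $1\le h\le\gamma$. The main result of G.~Carron in \cite{Car} is the following.

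\begin{thm}[\cite{Car}]\label{carron}
Suppose that $L_\lambda$ is gaugeable with constant $\gamma$ for some $\lambda>n-2$, and that
\begin{equation}\label{Sob}\tag{Sob}
\forall\psi\in\cC_0^\infty(M)\colon\quad\mu\|\psi\|^2_{\frac{2n}{n-2}}\le\|d\psi\|_2^2
\end{equation}
for some $\mu>0$. Then $C^{-1}R^n\le\vol B(x,R)\le CR^n$, where $C=C(n,\lambda,\gamma,\mu)$.
\end{thm}

The lower bound follows from \eqref{Sob} alone, so the point is the upper bound. Later, Carron, Mondello and Tewodrose \cite{CMT} showed that for $\lambda>n-2$ a conformal change by a power of $h$ gives a Bakry--\'Emery condition in dimension $N=n+\frac{(n-2)^2}{\lambda-(n-2)}$. This yields doubling, with the exponent $N>n$, without \eqref{Sob}; see \cite{BRRT} for a non smooth version. On closed manifolds, Antonelli and Xu \cite{AX} bounded the total volume under a positive spectral Ricci bound, in the sharp range $\lambda\ge\frac{n-2}{n-1}$. Our first result is a comparison theorem for balls in this range.

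\begin{theo}\label{A}
Suppose that $L_\lambda$ is gaugeable with constant $\gamma$ for some $\lambda\ge\frac{n-2}{n-1}$. Then for all $x\in M$ and $0<r\le R$:
\begin{enumerate}[i)]
\item $\vol B(x,R)\le(2+\log_2n)^n\,\gamma^{n/\lambda}\,\omega_nR^n$,
\item $\displaystyle\limsup_{\rho\to\infty}\frac{\vol B(x,\rho)}{\omega_n\rho^n}\le\gamma^{n/\lambda}$,
\item $\displaystyle\frac{\vol B(x,R)}{R^n}\le\gamma^{2(n-1)/\lambda}\,\frac{\vol B(x,r)}{r^n}$.
\end{enumerate}
\end{theo}

The other conclusions drawn in \cite{Car} from the hypotheses of Theorem \ref{carron} remain true.

\begin{theo}\label{B}
In the setting of Theorem \ref{A}, there is $C=C(n,\lambda,\gamma)$ such that every ball $B$ of radius $r$ satisfies the Poincar\'e inequality
\begin{equation}\label{P}\tag{P}
\forall\psi\in\cC^1(B)\colon\quad\int_B(\psi-\psi_B)^2\dv_g\le Cr^2\int_B|d\psi|^2\dv_g,
\end{equation}
where $\psi_B$ is the mean of $\psi$ on $B$. The heat kernel satisfies the two-sided Li--Yau estimates. If $M$ is non compact, the Riesz transform $d\Delta^{-1/2}$ is bounded on $L^p$ for all $p\in(1,\infty)$.
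\end{theo}

The hypotheses of Theorem \ref{A} are sharp, even if \eqref{Sob} is assumed.

\begin{theo}\label{C}
In each of the following cases there is a complete manifold $(M^n,g)$ satisfying \eqref{Sob}, with a point $o$, that has the stated properties.
\begin{enumerate}[i)]
\item Let $n\ge3$ and $0<\lambda<\frac{n-2}{n-1}$. Then $L_\lambda$ is gaugeable and the volume growth is exponential.
\item Let $n\ge4$, $\lambda>0$, $\gamma>1$ and $A<\gamma^{n/\lambda}$. Then $L_\lambda$ is gaugeable with constant $\gamma$, and $\vol B(o,R)\ge A\,\omega_nR^n$ for all large $R$.
\item Let $n\ge4$, $\lambda>0$, and let $\mathcal V\colon\R_+\to\R_+$ be any non decreasing function. Then $L_\lambda$ is non negative, and $\vol B(o,R)\ge\mathcal V(R)$ for all $R\ge3$.
\end{enumerate}
\end{theo}

Part iii) shows that Castillon's theorem has no analogue in dimension $n\ge4$. This was suspected in \cite{Car}, and the question is left open in \cite{Car2}, where it is shown that rotationally symmetric metrics give no counterexample for balls centered at the pole. In dimension three the answer is different.

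\begin{theo}\label{D}
Let $n=3$ and suppose that $L_\lambda$ is non negative for some $\lambda>\frac12$. Then the capacity of every ball satisfies
$$\capa B(x,R)\le\frac{4\pi e\lambda}{2\lambda-1}\,R .$$
If moreover \eqref{Sob} holds, then $\vol B(x,R)\le\big(\frac{4\pi e\lambda}{(2\lambda-1)\mu}\big)^3R^3$.
\end{theo}

Here $\capa B$ is the infimum of $\|d\psi\|_2^2$ over compactly supported Lipschitz functions with $\psi\ge1$ on $B$. The hyperbolic space shows that Theorem \ref{D} fails for $\lambda=\frac12$. The volume bound was proved in \cite{Car2} for Cartan--Hadamard manifolds, whose geodesic spheres are smooth and connected. The topology of $3$-manifolds under related hypotheses is studied in \cite{Car3}.

Our last result concerns the Kato constant
$$\ka_T(V)=\sup_{x\in M}\int_0^T\big(e^{-t\Delta}V\big)(x)\,dt .$$

\begin{theo}\label{E}
Suppose that $\ka_T(\ricm)\le\eta<\frac{n-1}{n-2}$. Then there is $C=C(n,\eta)$ such that balls of radius at most $\sqrt T$ satisfy \eqref{P}, and
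$$\frac{\vol B(x,R)}{R^n}\le C\,\frac{\vol B(x,r)}{r^n}\qquad\text{for }0<r\le R\le\sqrt T .$$
If $\ka_T(\ricm)\le\frac12$, the last inequality holds with $C=e^{c_n\ka_T(\ricm)}$.
\end{theo}

In \cite{CMT}, doubling is proved for $\eta<\frac1{n-2}$, and the comparison with exponent $n$ carries a factor involving $\int_r^R\ka_{s^2}(\ricm)\frac{ds}s$. That factor may blow up as $r\to0$, and it is absent here.

Two questions remain open. We do not know whether the factor $(2+\log_2n)^n$ in Theorem \ref{A} can be removed, nor whether the volume bound of Theorem \ref{D} holds without \eqref{Sob}.

Several of our tools are borrowed. The conformal change of Section \ref{sec:global} goes back to Shen and Ye \cite{SY}; see also \cite{CMR,CMT}. For $\lambda=\frac{n-2}{n-1}$ the above formula gives $N=1$, and Lemma \ref{jac} is a form of the comparison theorem of Wylie and Yeroshkin \cite{WY} for that effective dimension. The proof of Theorem \ref{D} combines Castillon's test functions, as used in \cite{Car2}, with the Gauss--Bonnet formula on level sets, as in \cite{St,CL}. The new point is the choice of a quasilinear equation whose solutions are almost $1$-Lipschitz and have connected level sets. The examples in Theorem \ref{C} ii) and iii) adapt to Ricci curvature the drawstrings introduced for scalar curvature by Lee, Naber and Neumayer \cite{LNN} and by Kazaras and Xu \cite{KX}.

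After a short preliminary section, we prove Theorems \ref{A}, \ref{B} and \ref{E} in Section \ref{sec:global}, Theorem \ref{D} in Section \ref{sec:three}, and Theorem \ref{C} in Section \ref{sec:ex}.

\section{Preliminary}

\subsection{Schr\"odinger operators}\label{schr}
Let $V$ be locally Lipschitz and $L=\Delta-V$, so that solutions of $Lh=0$ are $\cC^2$. We use the following classical facts.
\begin{enumerate}[a)]
\item If $h>0$ and $Lh\ge0$, then $L$ is non negative. Conversely, if $L$ is non negative and $M$ is non compact, then $Lh=0$ has a positive solution \cite{FS}.
\item If $V\ge0$, $Lh\ge0$ and $1\le h\le\gamma$, then $L$ is gaugeable with constant $\gamma$. Indeed $1$ is a subsolution, so there is a solution between $1$ and $h$.
\item (Doob transform.) If $h>0$, then $L(hv)=v\,Lh+h\,\Delta_{h^2}v$, where $\Delta_{h^2}v=-h^{-2}\dive(h^2\nabla v)$.
\end{enumerate}

\subsection{A formula for level sets}
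Let $w$ be a smooth function. Where $dw\ne0$, let $\nu=\nabla w/|dw|$, let $H=\dive\nu$ and $\II$ be the mean curvature and second fundamental form of the level sets, and let $\nabla^\top$ be the tangential gradient.

\begin{lem}\label{level}
We have $\nabla_\nu\nu=\nabla^\top\log|dw|$ and
$$\dive(\nabla_\nu\nu)=\nu(H)+|\II|^2+\ricci(\nu,\nu).$$
\end{lem}
\begin{proof}
The first formula follows from $\nabla_\nu\nabla w=\nabla|dw|$. Every vector field satisfies $\dive(\nabla_XX)=X(\dive X)+\mathrm{tr}\big((\nabla X)^2\big)+\ricci(X,X)$. As $\nabla\nu$ takes its values in $\nu^\perp$, we have $\mathrm{tr}\big((\nabla\nu)^2\big)=|\II|^2$.
\end{proof}

\section{Volume growth estimate: gauge and Kato conditions}\label{sec:global}

\subsection{The setting}
Theorems \ref{A}, \ref{B} and \ref{E} will follow from a single statement.

\begin{thm}\label{main}
Let $\lambda\ge\frac{n-2}{n-1}$ and $\kappa\ge0$, and let $h\in\cC^2(M)$ satisfy
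$$1\le h\le\gamma,\qquad L_\lambda h\ge-\lambda\kappa h .$$
Set $\Gamma=\gamma^{1/\lambda}$ and $E=\exp(n^2\kappa\Gamma^4R^2)$. Then for $B=B(x,R)$, $0<r\le R$ and $\psi\in\cC^1(M)$:
\begin{align}
\vol B&\le E\,h(x)^{\frac{n-2}\lambda}\,\Gamma^n\omega_nR^n,\label{m1}\\
\vol B&\le E\,(2+\log_2n)^n\,\Gamma^n\omega_nR^n,\label{m2}\\
\vol B&\le E\,\Gamma^{2(n-1)}(R/r)^n\vol B(x,r),\label{m3}\\
\int_B(\psi-\psi_B)^2\dv_g&\le E\,2^{n+1}\Gamma^{2n+2}R^2\int_{B(x,3\Gamma R)}|d\psi|^2\dv_g.\label{m4}
\end{align}
\end{thm}

Approximating $h$ in the fine $\cC^2$ topology and renormalizing changes $\gamma$ and $\kappa$ arbitrarily little. So we may assume that $h$ is smooth. We set
$$f=\tfrac1\lambda\log h,\qquad\varphi=\tfrac{f}{n-1},\qquad\bar g=e^{2f}g .$$
Then $g\le\bar g\le\Gamma^2g$, so $\bar g$ is complete, and the hypothesis reads
\begin{equation}\label{eqf}
\Delta f\ge\ricm+\lambda|df|^2-\kappa .
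\end{equation}
We write $\bar d$ for the distance of $\bar g$ and $\bar B$ for its closed balls. Note that $B(x,R)\subset\bar B(x,\Gamma R)$.

\subsection{The Jacobian estimate}
Fix $x\in M$ and let $(t,\theta)$ be the polar coordinates of $\bar g$ centered at $x$, up to the cut locus. Along each radial geodesic, define the $g$-arclength $s$ and a third parameter $\tau$, both vanishing at $x$, by
$$ds=e^{-f}dt,\qquad d\tau=e^{-2(n-2)\varphi}dt=e^{-(n-3)\varphi}ds .$$
In particular $\Gamma^{-2}t\le\tau\le t$. Define $z>0$ by
\begin{equation}\label{polar}
\dv_g=z^{n-1}e^{-2f}dt\,d\theta=z^{n-1}e^{-2\varphi}d\tau\,d\theta .
\end{equation}

\begin{lem}\label{jac}
Along each radial geodesic, $(z/\tau)^{n-1}e^{-\kappa\Gamma^2\tau^2}$ is non increasing, and it tends to $e^{(n-2)f(x)}$ at $x$.
\end{lem}
\begin{proof}
We apply Lemma \ref{level} to $w=t$, for which $|dt|=e^f$ and $\nu=e^f\partial_t$. A prime denotes the derivative along $\nu$, that is with respect to $s$. We have $\nabla_\nu\nu=\nabla f-f'\nu$, whose divergence is $-\Delta f-f''-Hf'$. Hence
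$$H'+f''+Hf'+|\II|^2=-\Delta f-\ricci(\nu,\nu).$$
With \eqref{eqf}, $|\II|^2\ge\frac{H^2}{n-1}$ and $\lambda\ge\frac{n-2}{n-1}$, this gives
$$(H+f')'+Hf'+\frac{H^2}{n-1}+\frac{n-2}{n-1}f'^2\le\kappa .$$
By \eqref{polar}, $H=(n-1)(z'/z-\varphi')$. When we substitute, the terms in $\varphi'^2$ cancel, and we are left with
$$z''+(n-3)\varphi'z'\le\frac\kappa{n-1}z .$$
Equivalently $\frac{d^2z}{d\tau^2}\le\frac{\kappa}{n-1}e^{2(n-3)\varphi}z$, and the right hand side is at most $\beta^2z$ for $\beta^2=\frac{\kappa\Gamma^2}{n-1}$. Since $z$ vanishes at $\tau=0$, the Sturm comparison shows that $z/\sinh(\beta\tau)$ is non increasing (read $z/\tau$ if $\kappa=0$). The function $u^{-1}e^{-u^2/6}\sinh u$ is non increasing, so the monotonicity follows.

Finally, as $t\to0$ we have $\dv_g\sim e^{-nf(x)}t^{n-1}dt\,d\theta$. Thus $z^{n-1}\sim e^{-(n-2)f(x)}t^{n-1}$, while $\tau^{n-1}\sim e^{-2(n-2)f(x)}t^{n-1}$.
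\end{proof}

\subsection{Proof of Theorem \ref{main}}
All the geodesics used below have $\bar g$-length at most $n\Gamma R$, so that $e^{\kappa\Gamma^2\tau^2}\le E$ along them.

\subsubsection{Proof of \eqref{m1}}
By Lemma \ref{jac}, $z^{n-1}e^{-2f}\le Ee^{(n-2)f(x)}t^{n-1}$. We integrate this over $t\le\Gamma R$.

\subsubsection{Proof of \eqref{m2}}
We move the center of the polar coordinates. Let $\varrho=\Gamma R$. For $j\ge1$, let $m_j\ge0$ be the minimum of $f$ on $\bar B(x,j\varrho)$, attained at $x_j$. We claim that
\begin{equation}\label{choice}
(n-2)(m_j-2m_{j+1})\le2m_1\quad\text{for some }j\le1+\log_2(n-2).
\end{equation}
Indeed, suppose that the inequality fails for $j=1,\dots,l$. Then $m_{j+1}\le m_j/2$ for these $j$, and $2m_1<(n-2)m_l\le(n-2)2^{1-l}m_1$. Hence $2^l<n-2$, which proves the claim.

Fix such a $j$; note that $j+1\le n$. Let $y\in\bar B(x,\varrho)$. A minimizing $\bar g$-geodesic from $x_j$ to $y$ has length at most $(j+1)\varrho$, and each of its points $p$ satisfies
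$$2\bar d(x,p)\le\bar d(x,x_j)+\bar d(x_j,y)+\bar d(y,x)\le2(j+1)\varrho .$$
So $f\ge m_{j+1}$ along it. In polar coordinates centered at $x_j$, we thus have $\tau^{n-1}\le e^{-2(n-2)m_{j+1}}t^{n-1}$ at $y$. Since $f(y)\ge m_1$, Lemma \ref{jac} and \eqref{choice} give at $y$
$$z^{n-1}e^{-2f}\le E\,e^{(n-2)(m_j-2m_{j+1})-2m_1}t^{n-1}\le E\,t^{n-1}.$$
Therefore $\vol\bar B(x,\varrho)\le E\omega_n(j+1)^n\varrho^n$.

\subsubsection{Proof of \eqref{m3}}
Let $D_\sigma=\{\tau<\sigma\}$ and $d\mathrm m=e^{2\varphi}\dv_g=z^{n-1}d\tau\,d\theta$. For $\sigma'\le\sigma$, Lemma \ref{jac} and a rescaling of $\tau$ give
$$\mathrm m(D_\sigma)\le e^{\kappa\Gamma^2\sigma^2}(\sigma/\sigma')^n\,\mathrm m(D_{\sigma'}).$$
We take $\sigma=\Gamma R$ and $\sigma'=\Gamma^{-\frac{n-3}{n-1}}r$. Since $\tau\le t$, the set $D_\sigma$ contains almost all of $B(x,R)$. Since $s\le\Gamma^{\frac{n-3}{n-1}}\tau$, we have $D_{\sigma'}\subset B(x,r)$. Moreover $\dv_g\le d\mathrm m\le\Gamma^{\frac2{n-1}}\dv_g$. The total power of $\Gamma$ is $\frac{2+n(2n-4)}{n-1}=2(n-1)$.

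\subsubsection{Proof of \eqref{m4}}
We follow the proof of the segment inequality of Cheeger and Colding \cite{CC}. For almost all $y,y'\in B$ there is a unique minimizing $\bar g$-geodesic $c_{y,y'}\colon[0,1]\to M$ from $y$ to $y'$. Its $g$-speed is at most $2\Gamma R$, so it stays in $B(x,2\Gamma R)$.

Fix $y$ and $\sigma\in[\frac12,1]$. In polar coordinates centered at $y$, the injective map $y'\mapsto c_{y,y'}(\sigma)$ is $(t,\theta)\mapsto(\sigma t,\theta)$. By \eqref{polar} and Lemma \ref{jac}, its Jacobian with respect to $\dv_g$ is at least
$$\sigma\,\Gamma^{-2}E^{-1}\Big(\frac{\tau(\sigma t)}{\tau(t)}\Big)^{n-1}\ge2^{-n}\Gamma^{-2n}E^{-1}.$$
Using the symmetry between $y$ and $y'$, we obtain
\begin{align*}
\iint_{B\times B}|\psi(y)-\psi(y')|^2&\le8\Gamma^2R^2\iint_{B\times B}\int_{1/2}^1|d\psi|^2(c_{y,y'}(\sigma))\,d\sigma\\
&\le2^{n+2}\Gamma^{2n+2}ER^2\vol B\int_{B(x,2\Gamma R)}|d\psi|^2\dv_g .
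\end{align*}
The left hand side equals $2\vol B\int_B(\psi-\psi_B)^2\dv_g$.\qed

\subsection{Proof of Theorem \ref{A}}
Here $\kappa=0$, so i) and iii) are \eqref{m2} and \eqref{m3}. For ii), we may normalize $h$ so that $\inf h=1$. The upper limit does not depend on $x$, so it suffices to take the infimum over $x$ in \eqref{m1}.\qed

\subsection{Proof of Theorem \ref{B}}
By Jerison's argument (see \cite{HK}), \eqref{m3} and \eqref{m4} imply \eqref{P}. Doubling and \eqref{P} are equivalent to the Li--Yau estimates \cite{SC}, and they imply the boundedness of the Riesz transform for $1<p\le2$ \cite{CD}. For $2<p<\infty$, by \cite{CJKS} it is enough to prove that
\begin{equation}\label{RH}
\sup_{B(x,r)}|du|\le\frac Cr\fint_{B(x,2r)}|u|\dv_g
\end{equation}
for every harmonic function $u$ on $B(x,2r)$.

Let $v=|du|^{\frac{n-2}{n-1}}$. Where $du\neq0$, Bochner's formula and the refined Kato inequality give Yau's inequality $\Delta v\le\frac{n-2}{n-1}\ricm v$, hence $L_\lambda v\le0$. By the Doob transform, $(v/h-\eps)_+$ is a weak subsolution for $\Delta_{h^2}$ for each $\eps>0$. The measure $h^2\dv_g$ is comparable to $\dv_g$, so it satisfies doubling and \eqref{P}. Its non negative subsolutions therefore satisfy the $L^p$ mean value inequality for every $p>0$ \cite{SC}. We take $p=2\frac{n-1}{n-2}$, let $\eps\to0$, and use Caccioppoli's inequality. For $y\in B(x,r)$ we get
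$$|du|^2(y)\le C\fint_{B(y,r/4)}|du|^2\dv_g\le\frac C{r^2}\sup_{B(x,3r/2)}u^2 .$$
The $L^1$ mean value inequality for $|u|$ now gives \eqref{RH}.\qed

\subsection{Proof of Theorem \ref{E}}
The following is proved in \cite[Section 3.1]{CMT}. If $V\ge0$ is locally Lipschitz and $\ka_T(V)\le1-e^{-\beta T}$, then there is $h\in\cC^2(M)$ with
$$1\le h\le2e^{\beta T},\qquad\Delta h-Vh=2\beta(1-h).$$
For $V=\lambda\ricm$, Theorem \ref{main} then applies with $\gamma=2e^{\beta T}$ and $\kappa=2\beta/\lambda$.

For the first assertion, take $\lambda=\frac{n-2}{n-1}$ and $e^{-\beta T}=1-\lambda\eta$, where we may assume $\eta>0$. For $R\le\sqrt T$, both $\Gamma$ and $E$ are bounded in terms of $n$ and $\eta$. We conclude by \eqref{m3}, \eqref{m4} and Jerison's argument, which is local.

If $0<\ka:=\ka_T(\ricm)\le\frac12$, take $\lambda=\frac1{2\ka}$ and $e^{\beta T}=2$. Then $\Gamma=16^{\ka}$ and $\kappa T=4\ka\log2$, so $E\Gamma^{2(n-1)}\le e^{c_n\ka}$. The case $\ka=0$ is the Bishop--Gromov theorem.\qed

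\section{Case of dimension three}\label{sec:three}

This section proves Theorem \ref{D}. Since \eqref{Sob} gives $\mu(\vol B)^{1/3}\le\capa B$, only the capacity has to be estimated.

\subsection{Reduction to a simply connected manifold with one end}
If $\ricci\ge0$, then Bishop's inequality, with truncations of $\min\{1,R/d(x,\cdot)\}$ as test functions, gives $\capa B(x,R)\le4\pi R$, which is enough. So we assume $\ricm\not\equiv0$. Testing with constants shows that $M$ is not compact. By \S\ref{schr}~a), $L_\lambda$ is also non negative on the universal cover $\widetilde M$.

We use the spectral splitting theorem of \cite{APX,CMMR}: a complete $n$-manifold with at least two ends, on which $L_\lambda$ is non negative for some $\lambda>\frac{n-1}4$, is a Riemannian product $\R\times N$ with $\ricci\ge0$. Hence $\widetilde M$ has exactly one end.

Let $\psi\ge0$ be a test function for the capacity of a ball of $\widetilde M$. Its maximum over the fibers is a test function for the projected ball, with no larger energy. So we may assume that $M$ is simply connected and has one end.

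\subsection{A substitute for the distance function}
Fix $x$ and $R$. Fix $\alpha\ge2$ such that $c:=4-\frac2\alpha-\frac2\lambda>0$, and set $T=(2\alpha+1)R$. Let $\Omega\supset B(x,T+1)$ be a bounded connected smooth open set with connected complement. For small $\eps>0$, let $S=\partial B(x,\eps)$ and $U=\Omega\setminus\overline{B(x,\eps)}$.

For an even integer $q\ge4$, let $w=w_q$ minimize
$$\int_U\Big(\frac{|dw|^2}2+\frac{|dw|^q}q\Big)\dv_g$$
among functions equal to $0$ on $S$ and to $T$ on $\partial\Omega$. It solves
\begin{equation}\label{pde}
\dive\big((1+|dw|^{q-2})\nabla w\big)=0 .
\end{equation}
This equation is non degenerate and has bounded ellipticity ratio, so $w$ is smooth on $\overline U$ \cite[Chapter 4]{LU}. By the maximum principle and Hopf's lemma, $0<w<T$ in $U$ and $dw\neq0$ on $S$. We extend $w$ by $0$ on $B(x,\eps)$ and by $T$ outside $\Omega$. In this section we write
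$$s=|dw|,\qquad a(s)=s+s^{q-1}.$$

\begin{lem}\label{w}
\begin{enumerate}[i)]
\item For each regular value $t\in(0,T)$, the surface $\{w=t\}$ is connected.
\item As $q\to\infty$, we have $\int_U(s-1)_+\dv_g\to0$ and $\limsup\int_Ss^j\le\mathrm{area}(S)$ for $j=1,2$. Along a subsequence, $\limsup\,\sup_{B(x,R)}w\le R$.
\end{enumerate}
\end{lem}
\begin{proof}
By the maximum principle, every component of $\{w<t\}$ contains $B(x,\eps)$, and every component of $\{w>t\}$ contains $M\setminus\Omega$. So both sets are connected. As $H_1(M)=0$, the Mayer--Vietoris sequence gives i).

Green's formula and the comparison with $\min\{d(x,\cdot)-\eps,T\}$ give
$$T\int_Sa(s)=\int_U(s^2+s^q)\dv_g\le q\vol\Omega .$$
Hence $\|s\|_{L^q(U)}$ and $\|s\|_{L^{q-1}(S)}$ have upper limits at most $1$. This gives the first two assertions of ii). It also shows that a subsequence of $(w_q)$ converges uniformly to a $1$-Lipschitz function vanishing at $x$.
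\end{proof}

\subsection{An integral estimate}
Let $\psi(t)=(T-t)^\alpha$ and $\phi=\psi^2$. We introduce
$$\zeta(s)=s^2+2a(s)\int_s^\infty\frac{\sigma\,d\sigma}{a(\sigma)} .$$
It satisfies
\begin{equation}\label{zeta}
\zeta-\frac a{a'}\zeta'=s^2,\qquad s\le\zeta\le9(s+s^2).
\end{equation}
The identity follows by differentiation. The lower bound is clear for $s\ge1$. For $s\le1$, we have $\sigma/a(\sigma)\ge\frac12$ on $[s,1]$, so $\zeta\ge s^2+s(1-s)$. The upper bound follows from $\sigma/a(\sigma)\le\min\{1,\sigma^{2-q}\}$.

\begin{lem}\label{GB}
If $H$ denotes the mean curvature of $S$, then
$$\int_U\phi''(w)s^2\dv_g\le8\pi\int_0^T\phi\,dt+2\int_U\phi(w)\,s\ricm\dv_g+\int_S\big(\phi(0)sH-\phi'(0)\zeta(s)\big).$$
\end{lem}
\begin{proof}
We first work on $\{s>0\}$, with the notation of Lemma \ref{level}. Let $K$ be the Gauss curvature of the level sets, and let $Y=\nabla_\nu\nu-H\nu$. Lemma \ref{level} and the Gauss equation give
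$$\dive Y=|\II|^2-H^2+\ricci(\nu,\nu)=\scal-\ricci(\nu,\nu)-2K\ge-2\ricm-2K .$$
Equation \eqref{pde} reads $a'\nu(s)=-aH$. Therefore
\begin{equation}\label{Ys}
\la Y,\nabla s\ra=\frac{|\nabla^\top s|^2}s-H\nu(s)\ge\frac a{a'}H^2\ge0 .
\end{equation}
With \eqref{zeta}, it also gives $\dive(\zeta(s)\nu)=Hs^2$. Consider the vector field
$$Z=\phi(w)\,s\,Y+\phi'(w)\zeta(s)\nu .$$
Since $\la Y,\nabla w\ra=-Hs$, the terms in $\phi'$ cancel in $\dive Z$. Using $\phi''\ge0$ and $\zeta\ge s$, we get
\begin{equation}\label{divZ}
\dive Z\ge\phi''s^2-2\phi\,s\ricm+\phi\,Q,\qquad\text{where }Q=\frac a{a'}H^2-2Ks .
\end{equation}

We now deal with the critical points of $w$; the constants $C$ in this proof may depend on $w$. The Gauss equation gives $2K\le\frac12H^2+C$, and $a/a'\ge s/2$ when $s$ is small. Where $s$ is not small, $K$ is bounded. Hence $Q\ge-Cs$ on $\{s>0\}$.

Let $\chi$ be smooth and non decreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. We apply the divergence theorem to $\chi(s/\delta)Z$. This field vanishes on $\partial\Omega$. For small $\delta$, its outward flux through $S$ is the last integral in the statement. By \eqref{Ys}, \eqref{zeta} and $|\nabla s|\le|\nabla dw|\le C$,
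$$\delta^{-1}\chi'(s/\delta)\la Z,\nabla s\ra\ge-C\,\mathbf 1_{\{\delta\le s\le2\delta\}},$$
and the integral of the right hand side tends to $0$ with $\delta$. By Fatou's lemma, the integral over $\{s>0\}$ of the right hand side of \eqref{divZ} is at most the flux through $S$.

Finally, the coarea formula, Sard's theorem, Lemma \ref{w} i) and the Gauss--Bonnet formula give
$$\int_{\{s>0\}}\phi\,Q\dv_g\ge-2\int_0^T\phi(t)\Big(\int_{\{w=t\}}K\Big)dt\ge-8\pi\int_0^T\phi\,dt.\qedhere$$
\end{proof}

\subsection{End of the proof of Theorem \ref{D}}
The function $\psi(w)$ is Lipschitz with compact support. Let $\mathcal E=\|d(\psi(w))\|_2^2$. Since $\phi''=(4-\frac2\alpha)\psi'^2$, the left hand side in Lemma \ref{GB} equals $(4-\frac2\alpha)\mathcal E$. By Lemma \ref{w} ii) and the non negativity of $L_\lambda$, as $q\to\infty$,
$$2\int_U\phi(w)\,s\ricm\dv_g\le2\int_M\psi(w)^2\ricm\dv_g+o(1)\le\frac2\lambda\mathcal E+o(1).$$
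On $S$ we have $|H|=O(1/\eps)$, and $\mathrm{area}(S)=O(\eps^2)$. By \eqref{zeta} and Lemma \ref{w} ii), the upper limit of the boundary term is at most $O(\eps)$. Hence
$$c\,\limsup_{q\to\infty}\mathcal E\le\frac{8\pi T^{2\alpha+1}}{2\alpha+1}+O(\eps).$$
Along a subsequence, $\psi(w)\ge(T-R)^\alpha-o(1)$ on $B(x,R)$. Letting $q\to\infty$ and then $\eps\to0$, we obtain
$$\capa B(x,R)\le\frac{8\pi}c\,\frac{T^{2\alpha+1}}{(2\alpha+1)(T-R)^{2\alpha}}=\frac{8\pi}c\Big(1+\frac1{2\alpha}\Big)^{2\alpha}R .$$
It remains to let $\alpha\to\infty$.\qed

\section{Examples}\label{sec:ex}

\subsection{A tree of Euclidean spaces: proof of Theorem \ref{C} i)}
Let $y\colon\R\to(0,\infty)$ be smooth, even and convex, with $y(r)=|r|$ for $|r|\ge1$. Then $|y'|\le1$. The metric $dr^2+y^2g_{\bS^{n-1}}$ has Ricci eigenvalues $-(n-1)\frac{y''}y$ and $-\frac{y''}y+(n-2)\frac{1-y'^2}{y^2}$, so that $\ricm=(n-1)y''/y$. Choose $\beta$ with $(n-1)\lambda<\beta<n-2$. Then
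\begin{equation}\label{neck}
\Delta y^{-\beta}=\beta\Big(\frac{y''}y+(n-2-\beta)\frac{y'^2}{y^2}\Big)y^{-\beta}\ge\frac\beta{n-1}\ricm y^{-\beta}.
\end{equation}

Let $p_1,p_2,p_3\in\R^n$ be at mutual distance $D\ge10$, and let $P$ be the complement of the three open unit balls centered at these points. Color the edges of the $3$-regular tree with $1,2,3$, so that each color appears once at each vertex. Take one copy of $P$ for each vertex. For each edge of color $i$, join the unit spheres around $p_i$ in the two adjacent copies by the neck $\{|r|\le1\}$. We obtain a smooth complete manifold $M$ with exponential volume growth.

Cutting the necks at $r=0$ divides $M$ into isometric pieces, each bi-Lipschitz to $P$. The exterior domain $P$ satisfies \eqref{Sob} for compactly supported functions that need not vanish on $\partial P$. Summing over the pieces gives \eqref{Sob} on $M$.

Let $\xi$ be a smooth function equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$, with $0\le\xi\le1$. Define a smooth bounded function $v\ge0$ on $M$ by $v=y^{-\beta}$ on the necks and by
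$$v(x)=\sum_i|x-p_i|^{-\beta}\prod_{j\ne i}\xi(|x-p_j|)$$
on each copy of $P$. Each $|x-p_i|^{-\beta}$ is strictly superharmonic, and the errors due to the cut-offs are $O(D^{-\beta})$ and supported in the annuli $2\le|x-p_j|\le3$. So $\Delta v\ge0$ on $P$ when $D$ is large.

Let $h=1+Av$. Then $L_\lambda h\ge0$ on each copy of $P$. On the necks, $y\le1$ and \eqref{neck} give $L_\lambda h\ge\big(A(\frac\beta{n-1}-\lambda)-\lambda\big)\ricm$, which is non negative for large $A$. We conclude by \S\ref{schr}~b).\qed

\subsection{Drawstrings}
From now on $n\ge4$. We write $\R^n=\R^{n-1}_x\times\R_t$, and $d_x$, $\nabla^2_x$ and $\Delta_x=-\sum\partial_{x_i}^2$ refer to the variable $x$.

\begin{lem}\label{string}
Let $F>0$, $0<\lambda<a$, $0<\rho\le\frac14$, and let $I$ be a compact interval. Set $\mathcal T=\{|x|<\rho,\ \mathrm{dist}(t,I)<\rho\}$. There are non negative functions $f,W\in\cC_0^\infty(\mathcal T)$, with arbitrarily small $L^n$ norms, such that
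$$f\le F,\qquad f=F\text{ on }\{0\}\times I,\qquad|x|\,|d_xf|\le1,$$
and such that the metric $g=dx^2+e^{-2f}dt^2$ satisfies $L_\lambda e^{af}\ge-We^{af}$.
\end{lem}
\begin{proof}
For any $f(x,t)$, the Ricci tensor of $g$ has no mixed terms, and
$$\ricci|_{\R^{n-1}}=\nabla_x^2f-d_xf\otimes d_xf,\qquad\ricci(e^f\partial_t,e^f\partial_t)=-\Delta_xf-|d_xf|^2 .$$
Moreover
\begin{equation}\label{lap}
e^{-af}\Delta e^{af}=a\Delta_xf-a(a-1)|d_xf|^2-ae^{2f}\big(f_{tt}+(a+1)f_t^2\big).
\end{equation}
Fix cut-off functions $\chi(t)$ and $\xi(x)$ with values in $[0,1]$, equal to $1$ on $I$ and on $\{|x|\le\rho/2\}$ respectively, whose product has compact support in $\mathcal T$. For small $\eps>0$, set
$$\delta=e^{-F/\eps},\qquad\ell=-\tfrac12\log(|x|^2+\delta^2),\qquad f=\eps\,\chi\,\xi\,\ell .$$
On $\mathcal T$ we have $0\le\ell\le\log\frac1{|x|}$ and $\eps\ell\le F$, with equality in the latter for $x=0$. Also $|x|\,|d_xf|\le C\eps$. Here and below, $C$ does not depend on $\eps$.

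Let $G=(|x|^2+\delta^2)^{-1}$. Then $\nabla^2_x\ell=-G\,\mathrm{Id}+2G^2x\otimes x$, so that
$$\nabla_x^2\ell\ge-G,\qquad\Delta_x\ell\ge(n-3)G\ge G,\qquad|d_x\ell|^2\le G .$$
This is where $n\ge4$ is used. On $\{|x|\le\rho/2\}$ we deduce that $\Delta_xf\ge0$, $\nabla_x^2f\ge-\Delta_xf$ and $|d_xf|^2\le\eps\Delta_xf$. Hence $\ricm\le(1+\eps)\Delta_xf$ there, and \eqref{lap} gives, for small $\eps$,
$$e^{-af}L_\lambda e^{af}\ge\big(a-a^2\eps-\lambda(1+\eps)\big)\Delta_xf-C\eps\ell\ge-C\eps\ell .$$
On $\{|x|\ge\rho/2\}$, $f$ is $O(\eps)$ in $\cC^2$, so the same quantity is $O(\eps)$. It vanishes outside the support of $\chi\xi$. We can therefore take for $W$ the product of $C\eps(1+\ell)$ with a fixed cut-off function. The $L^n$ norms of $f$ and $W$ are $O(\eps)$.
\end{proof}

Consider now a locally finite family of disjoint segments in $\R^n$, surrounded by a locally finite family of disjoint tubes $\mathcal T_j$. We apply Lemma \ref{string} in each tube, with constants $F_j$, and keep the Euclidean metric elsewhere. We obtain a smooth metric $g\le\mathrm{eucl}$, for which the length of the $j$-th segment is multiplied by $e^{-F_j}$. With $f=\sum f_j$ and $W=\sum W_j$, we have
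$$\dv_g=e^{-f}dp,\qquad L_\lambda e^{af}\ge-We^{af},$$
where $dp$ is the Lebesgue measure. Let $\eta>0$. By H\"older's inequality in each tube, we can choose the $L^n$ norms so small that
\begin{equation}\label{small}
\int f\,dp\le1,\qquad\|W\|_{n/2}\le\eta,\qquad\sup_{p'}\int\frac{W(p)\,dp}{|p-p'|^{n-2}}\le\eta .
\end{equation}
In particular $\vol_gX\ge|X|-1$ for every measurable set $X$.

\subsection{Proof of Theorem \ref{C} ii)}
Choose $F>0$, $a>\lambda$ and $\sigma>0$ such that
$$e^{aF}<\gamma,\qquad(e^{-F}+\sigma)^{-n}>A .$$
Let $\{\theta_i\}$ be a finite $\sigma$-dense subset of $\bS^{n-1}$. We use the segments $[j^2,(j+1)^2-1]\,\theta_i$ for $j\ge1$, all with the constant $F$. Since $e^{-2F}\mathrm{eucl}\le g\le\mathrm{eucl}$, the metric $g$ is complete and satisfies \eqref{Sob}.

The $g$-length of $[0,r]\,\theta_i$ is at most $e^{-F}r+O(\sqrt r)$ as $r\to\infty$. Hence $d_g(0,p)\le(e^{-F}+\sigma+o(1))|p|$ as $|p|\to\infty$. It follows that $\vol B(0,R)\ge A\omega_nR^n$ for large $R$.

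Let $h_0=e^{af}$. The operator $\Delta_{h_0^2}$ is uniformly elliptic in divergence form. By \cite{LSW}, its Green kernel is at most $C|p-p'|^{2-n}$, where $C$ depends only on $n,a,F$. By \eqref{small}, the positive operator $v\mapsto\Delta_{h_0^2}^{-1}(Wv)$ has norm at most $C'\eta$ on $L^\infty$, with $C'=C'(n,a,F)$. For small $\eta$, the Neumann series gives a function $v$ with
$$\Delta_{h_0^2}v=Wv,\qquad1\le v\le(1-C'\eta)^{-1}\le\gamma e^{-aF}.$$
By the Doob transform, $h=h_0v$ satisfies $L_\lambda h\ge0$ and $1\le h\le\gamma$. We conclude by \S\ref{schr}~b).\qed

\subsection{Proof of Theorem \ref{C} iii)}
Choose $t_0=0$ and $t_j\ge t_{j-1}+2$ such that $\omega_{n-1}t_j-1\ge\mathcal V(2j+3)$ for $j\ge1$. We use the segments $\{0\}\times[t_{j-1}+1,t_j]$, with $\rho=\frac14$ and $F_j=\log(t_j-t_{j-1})$. We apply Lemma \ref{string} with $2\lambda$ in place of $\lambda$ and with $a=3\lambda$.

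The metric is $g=dx^2+b^2dt^2$ with $b=e^{-f}$. It is complete, because $g\ge dx^2$ and $g$ is Euclidean on $\{t\le0\}$ and on each slab $\{t_j+\frac14\le t\le t_j+\frac34\}$.

The segment $\{0\}\times[0,t_j]$ has $g$-length at most $2j$. So $B(0,2j+1)$ contains $\{|x|<1,\ 0\le t\le t_j\}$, whose volume is at least $\mathcal V(2j+3)$. Hence $\vol B(0,R)\ge\mathcal V(R)$ for all $R\ge3$.

We now prove \eqref{Sob} with a constant that depends only on $n$. Let $\psi\in\cC^\infty_0(\R^n)$ and fix $t$. The Hardy inequality $\int\frac{|u|}{|x|}dx\le\frac1{n-2}\int|d_xu|\,dx$ on $\R^{n-1}$ and the bound $|x|\,|d_xf|\le1$ give
$$\int|d_x(b\psi)|\,dx\le\int b\,|d_x\psi|\,dx+\frac12\int|d_x(b\psi)|\,dx .$$
By H\"older's inequality and the $L^1$ Sobolev inequality of $\R^{n-1}$, it follows that
\begin{align*}
\int|\psi|^{\frac n{n-1}}b\,dx&\le\|b\psi(\cdot,t)\|_{\frac{n-1}{n-2}}\,\|\psi(\cdot,t)\|_1^{\frac1{n-1}}\\
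&\le C_n\Big(\int b\,|d_x\psi|\,dx\Big)\Big(\int_{\R^n}|\partial_t\psi|\,dp\Big)^{\frac1{n-1}}.
\end{align*}
Both $b|d_x\psi|$ and $|\partial_t\psi|$ are at most $b|d\psi|_g$. Integrating in $t$, we obtain
$$\int|\psi|^{\frac n{n-1}}\dv_g\le C_n\Big(\int|d\psi|_g\dv_g\Big)^{\frac n{n-1}}.$$
Applied to a power of $|\psi|$, this gives \eqref{Sob} with a constant $\mu_n$ depending only on $n$.

Finally we choose $\eta=\mu_n$ in \eqref{small}. The operator $L_{2\lambda}+W$ has the positive supersolution $e^{af}$. By \S\ref{schr}~a), H\"older's inequality and \eqref{Sob},
$$2\lambda\int\ricm\psi^2\dv_g\le\int\big(|d\psi|_g^2+W\psi^2\big)\dv_g\le2\int|d\psi|_g^2\dv_g .$$
Thus $L_\lambda$ is non negative.\qed

\end{document}
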